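\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}

\title{Almost all trees have an $\alpha$-labelling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $\alpha$-labelling of a tree is a graceful labelling in which one side of the bipartition receives the small labels and the other side the large ones. Rosa introduced these labellings in 1967 as a tool for decomposing complete graphs. Not every tree has one, and it is an old problem, going back to Kotzig, whether almost every tree does. We show that the answer is yes: the proportion of $n$-vertex trees with no $\alpha$-labelling is exponentially small, whether or not isomorphic trees are identified. Earlier results for random trees gave only approximately graceful labellings. The proof builds on the idea of Keevash, Pokrovskiy, Sudakov and Yepremyan that a pseudorandom rainbow matching expands when combined with an arbitrary set of unused colours, and can therefore be enlarged by switching along short alternating paths. We pair this with a periodic packing based on cyclotomy, which takes the place of the nibble.
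\end{abstract}

\section{Introduction}

A \emph{graceful labelling} of a tree with $m$ edges is a bijection from its vertices to $\{0,\dots,m\}$ for which the absolute differences along the edges are distinct. It is an \emph{$\alpha$-labelling} if every label on one side of the bipartition is smaller than every label on the other side. Both notions are due to Rosa \cite{Rosa}. They were designed to attack Ringel's conjecture on decompositions of $K_{2m+1}$, which has since been proved for large $m$ by other means \cite{MPS,KS}. The $\alpha$-labellings are the more powerful of the two. A single one yields cyclic decompositions of infinitely many complete graphs, and it can be converted into many of the other labellings catalogued in Gallian's survey \cite{Gallian}.

The graceful tree conjecture asserts that every tree has a graceful labelling. The same statement for $\alpha$-labellings is false. The claw with every edge subdivided once is a counterexample, and Huang, Kotzig and Rosa \cite{HKR} found infinite families of others. The failure can be severe. Rosa and \v{S}ir\'a\v{n} \cite{RS} showed that in some $n$-vertex trees a labelling which separates the two sides has at most $5n/6+O(1)$ distinct differences. On the other hand, Kotzig \cite{Kotzig} proved in 1973 that every tree acquires an $\alpha$-labelling when any one of its edges is subdivided sufficiently often. The following conjecture goes back to that work.

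\begin{conjecture}\label{conj}
The proportion of $n$-vertex trees that have an $\alpha$-labelling tends to $1$ as $n\to\infty$.
\end{conjecture}

Exact labellings are known for special classes. Caterpillars have $\alpha$-labellings \cite{Rosa}, and trees with at most four leaves \cite{HKR} or with diameter at most five \cite{HH} are graceful. Brinkmann, Crevals, M\'elot, Rylands and Steffen \cite{BCMRS} studied the $\alpha$-labellings of all trees with up to $26$ vertices by computer. The general results are approximate. Adamaszek, Allen, Grosu and Hladk\'y \cite{AAGH} showed that trees of maximum degree $o(n/\log n)$, and hence almost all trees, have a labelling with distinct differences if $(1+o(1))n$ labels are allowed. They suggested that their method should also give an approximate version of $\alpha$-labellings. Letzter, Pokrovskiy and Williams \cite{LPW} proved that every tree has a bijective labelling with $(1-o(1))n$ distinct differences. For labels in a cyclic group, M\"uyesser and Pokrovskiy \cite{MP} obtained an exact result for trees of bounded degree. None of these results gives an $\alpha$-labelling, or a graceful one, for a positive proportion of trees. Our main theorem proves Conjecture~\ref{conj} in a strong form.

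\begin{theorem}\label{main}
There is $c>0$ such that, for all large $n$, the proportion of $n$-vertex trees with no $\alpha$-labelling is at most $e^{-cn}$. This holds both for isomorphism classes of trees and for trees on the vertex set $\{1,\dots,n\}$.
\end{theorem}

The standard consequences of an $\alpha$-labelling (see \cite{Rosa,Gallian}) now give the following. Harmonious labellings were defined by Graham and Sloane \cite{GS}.

\begin{corollary}
All but an exponentially small proportion of the trees $T$ with $m$ edges are graceful and harmonious, decompose $K_{m,m}$, and cyclically decompose $K_{2mx+1}$ for every integer $x\geq 1$.
\end{corollary}

Theorem~\ref{main} is deduced from a deterministic result, Theorem~\ref{technical}, which applies to any large tree with three properties that random trees share.

\subsection{Proof ideas}

\subsubsection*{Labellings as rainbow subgraphs}
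Let $T$ have $m$ edges and bipartition $(A,B)$. In an $\alpha$-labelling with the large labels on $B$, replace each label $y$ on $B$ by $m-y$. Differences then turn into sums, and the labels on either side may be translated freely. We arrive at the following equivalent problem, which is the one we work with.

\begin{quote}
Given intervals of integers $I_A,I_B$ with $|I_A|=|A|$ and $|I_B|=|B|$, find bijections $f:A\to I_A$ and $f:B\to I_B$ such that the sums $f(u)+f(v)$ along the edges $uv$ are distinct.
\end{quote}

We call $f(u)+f(v)$ the \emph{colour} of $uv$, and we treat labels on different sides as different objects. The interval $I_A+I_B$ has exactly $m$ elements, so every colour has to be used.

Two features make this delicate. First, a colour near an end of $I_A+I_B$ appears on very few pairs of labels, so it cannot be left for a final repair. Second, the sum $\sum_v \deg(v)f(v)$ is prescribed exactly. In a graceful labelling a leaf can be reflected in its neighbour without changing the difference on its edge, but this move is not available here.

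\subsubsection*{Expansion and periodic packings}
Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY} found nearly full transversals in Latin squares as follows. They begin with a large random rainbow matching $M$. For any set $D$ of colours, paths whose edges alternate between $D$ and $M$ join almost all pairs of vertices. This property survives small changes to $M$, so one can repeatedly switch along such paths to enlarge $M$, for as long as some colours are unused. We apply this idea to a matching that joins leaves of $T$ to their parents. The proof has four steps.

\begin{enumerate}[(S1)]
\item Label nearly all of $T$ by an explicit periodic pattern, so that the colours missed near the ends are known in advance. The pattern contains small gadgets which allow certain colours to be treated as residues modulo an integer $N$. It also contains a rainbow matching of leaves which expands in the above sense.
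\item Cover the missed colours near the two ends by small stars.
\item Deal with the remaining vertices, labels and colours greedily, taking whatever is needed from the matching of leaves.
\item Repair the matching by switchings. A second round of switchings moves the spare colours into a small set, where they are absorbed.
\end{enumerate}

In (S1) we split $T$ into many copies of a fixed forest, as in \cite{LPW}, and we pack the copies by Wilson's cyclotomic method \cite{Wilson}. The absorber in (S4) uses a template of Montgomery \cite{Mont}.

\section{Preliminaries}

A hierarchy such as $a\ll b\ll c$ means that the constants are chosen from right to left, each small enough in terms of those to its right. We write $x=y\pm z$ for $|x-y|\le z$, and $\mathrm e(t)$ for $e^{2\pi i t}$. All intervals are intervals of integers.

In a rooted tree $T$, the \emph{limb} at a vertex $v$ consists of $v$ and its descendants, and is rooted at $v$. We write $L_F(T)$ for the number of limbs isomorphic to the rooted tree $F$. Two limbs are either disjoint or nested. A \emph{twig} is a limb whose root is the only child of its parent, and this parent is the \emph{stalk} of the twig.

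\subsection{Arithmetic and combinatorial tools}

Throughout, $p$ is a prime with $p\equiv1\pmod{2k}$ and $1/p\ll 1/k$, and $H$ is the group of nonzero $k$th powers in $\F_p$. Note that $-1\in H$. A \emph{coset} is one of the $k$ cosets of $H$ in $\F_p^*$. An integer, or a residue modulo a multiple of $p$, \emph{lies in} a coset or in a family of cosets if its residue modulo $p$ does. The next lemma collects standard consequences of Weil's bound and of the evaluation of Gauss sums \cite[Chapter 5]{LN}.

\begin{lemma}\label{weil}\leavevmode
\begin{enumerate}[(i)]
\item Let $j\le 200$, let $z_1,\dots,z_j\in\F_p$ be distinct and let $\Gamma_1,\dots,\Gamma_j$ be cosets. Then at least $p/(2k^j)$ elements $y\in\F_p$ satisfy $y+z_i\in\Gamma_i$ for all $i$.
\item For every coset $\Gamma$ and every nonzero $t\in\F_p$ we have $|\sum_{x\in\Gamma}\mathrm e(tx/p)|\le\sqrt p$.
\end{enumerate}
\end{lemma}

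Summing (i) over cosets and over complete periods gives the form that we use for greedy choices. Since $-1\in H$, it also applies to conditions of the form $z-y\in S$.

\begin{corollary}\label{count}
Let $j\le200$ and let $S_1,\dots,S_j$ be families of at least $\gamma k$ cosets each. Let $z_1,\dots,z_j$ be integers such that $S_i=S_{i'}$ whenever $z_i\equiv z_{i'}\pmod p$. Then every interval $I$ with $|I|\ge2p$ contains at least $\gamma^j|I|/4$ integers $y$ with $y+z_i\in S_i$ for all $i$.
\end{corollary}

The periodic packing is built from the following maps.

\begin{lemma}\label{periodic}
Let $\Gamma_1,\Gamma_2,\Gamma_3$ be cosets, let $\iota\in\{0,1\}$ and let $w\in\Z$. There is a bijection $\varphi$ from the integers in $\Gamma_1$ to the integers in $\Gamma_2$ such that $\varphi(x)=x+w\pm p$, and such that $x\mapsto x+\varphi(x)$ is a bijection onto the integers in $\Gamma_3$ of parity $\iota$.
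\end{lemma}

\begin{proof}
By Lemma~\ref{weil}(i) there is $\beta\in\F_p$ with $\beta\Gamma_1=\Gamma_2$ and $(1+\beta)\Gamma_1=\Gamma_3$. Let $\varphi(x)$ be the unique $y\in[x+w-p,\,x+w+p)$ with $y\equiv\beta x\pmod p$ and $x+y\equiv\iota\pmod 2$. Then $\varphi(x+p)=\varphi(x)+p$. Hence $\varphi$ maps the class $x+p\Z$ bijectively onto the class $\beta x+p\Z$. Similarly, $x\mapsto x+\varphi(x)$ maps it bijectively onto the integers of parity $\iota$ in $(1+\beta)x+p\Z$.
\end{proof}

We call $w$ the \emph{shift} of $\varphi$. Finally, we need Montgomery's template.

\begin{lemma}[{\cite[Lemma 10.7]{Mont}}]\label{template}
For all large $m$ there is a bipartite graph of maximum degree at most $100$, with classes $P$ and $R_1\cup R_2$, where $|P|=3m$ and $|R_1|=|R_2|=2m$, such that for every $R^*\subseteq R_2$ of size $m$ there is a perfect matching between $P$ and $R_1\cup R^*$.
\end{lemma}

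\section{Expansion and its properties}

In this section $q>p$ is a prime and $N=pq$. We consider the complete bipartite graph between two copies of $\Z_N$, in which the edge $e=(x,y)$ has colour $c(e)=x+y$. We write $x(e)$ and $y(e)$ for its ends. For a matching $M$, the sets of first ends, second ends and colours are denoted by $X(M)$, $Y(M)$ and $C(M)$. The matching is \emph{rainbow} if its colours are distinct.

\subsection{Multiplicative matchings are expanding}

By Lemma~\ref{weil}(i) we can assign distinct integers $\beta_\Gamma\in[1,p-2]$ to the cosets $\Gamma$, with $\beta_\Gamma\in H$ and $1+\beta_\Gamma\in H$. For a family $S$ of cosets, put
\[
M(S)=\{(x,\beta_\Gamma x):\ \Gamma\in S,\ x\in\Z_N\text{ lies in }\Gamma\}.
\]
Both $\beta_\Gamma$ and $1+\beta_\Gamma$ are units in $\Z_N$. So $M=M(S)$ is a rainbow matching, and each of $X(M)$, $Y(M)$ and $C(M)$ is the set of residues that lie in $S$. If $S$ has at least $\gamma k$ cosets, then $|M|\ge\gamma N/2$. These matchings play the role of the random matching in \cite{KPSY}, because of the following estimate.

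\begin{lemma}\label{fourier}
Let $\widehat M(a,b)=\sum_{(x,y)\in M(S)}\mathrm e((ax+by)/N)$. Then $|\widehat M(a,b)|\le 2N/k$ for all $(a,b)\in\Z_N^2\setminus\{(0,0)\}$.
\end{lemma}

\begin{proof}
The coset $\Gamma$ contributes $\sum_x\mathrm e(t_\Gamma x/N)$, where $t_\Gamma=a+\beta_\Gamma b$ and $x$ runs over the residues in $\Gamma$. The differences between the $\beta_\Gamma$ are units, so $t_\Gamma=0$ for at most one coset. That coset contributes at most $N/k$. If $t_\Gamma\ne0$, the sum vanishes unless $q$ divides $t_\Gamma$, and in that case it has modulus at most $q\sqrt p$ by Lemma~\ref{weil}(ii). The total is at most $N/k+kq\sqrt p\le2N/k$.
\end{proof}

Given sets of colours $D_1,D_2$ and a matching $M'$, we say that $(x',y')\in M'$ \emph{links} $x$ to $y$ if $x+y'\in D_1$ and $x'+y\in D_2$. In that case $x,y',x',y$ is an alternating path of length three. The next lemma is our version of the expansion property in \cite{KPSY}.

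\begin{lemma}[Main expansion lemma]\label{expansion}
Let $1/q\ll1/p\ll1/k\ll\eta,\kappa\ll\gamma$. Let $S$ be a family of at least $\gamma k$ cosets, and let $M'\subseteq M(S)$ satisfy $|M(S)\setminus M'|\le\kappa N$. Let $D_1,D_2\subseteq\Z_N$ have size at least $\eta N$. Then all but at most $9\kappa N^2/\gamma$ pairs $(x,y)\in\Z_N^2$ are linked by at least $\gamma\eta^2N/8$ edges of $M'$.
\end{lemma}

\begin{proof}
Write $M=M(S)$ and $d_i=|D_i|/N$, and expand $1_{D_i}(z)=\sum_a\widehat D_i(a)\mathrm e(az/N)$. Then $\sum_a|\widehat D_i(a)|^2=d_i$. The number of edges of $M$ that link $x$ to $y$ is
\[
\xi(x,y)=\sum_{a,b}\widehat D_2(a)\widehat D_1(b)\widehat M(a,b)\,\mathrm e((bx+ay)/N).
\]
Choose $(x,y)$ uniformly at random. The mean of $\xi$ is $\bar\xi=d_1d_2|M|\ge\gamma\eta^2N/2$. By Parseval's identity and Lemma~\ref{fourier}, its variance is at most $4d_1d_2N^2/k^2$. Chebyshev's inequality shows that $\xi<\bar\xi/2$ with probability at most $64/(k\eta\gamma)^2\le\kappa/\gamma$.

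The expected number of edges of $M\setminus M'$ that link $x$ to $y$ is at most $d_1d_2\kappa N\le2\kappa\bar\xi/\gamma$. By Markov's inequality this number exceeds $\bar\xi/4$ with probability at most $8\kappa/\gamma$. Every other pair is linked by at least $\bar\xi/4$ edges of $M'$.
\end{proof}

\subsection{Switchings via expansion}

The two vertices that we wish to add to a matching may well form one of the exceptional pairs in Lemma~\ref{expansion}. As in \cite[Section 4]{KPSY}, we first match them using colours which already occur in the matching, and then mend the damage along alternating paths between typical pairs.

\begin{lemma}\label{switch}
Let $1/q\ll1/p\ll1/k\ll\eta,\kappa\ll\gamma$, and let $S$ and $M'$ be as in Lemma~\ref{expansion}. Let $D\subseteq\Z_N\setminus C(M')$ have size at least $\eta N$, and let $x_0\notin X(M')$ and $y_0\notin Y(M')$. Then there is a rainbow matching $M''$ with
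\[
X(M'')=X(M')\cup\{x_0\},\quad Y(M'')=Y(M')\cup\{y_0\},\quad C(M'')\subseteq C(M')\cup D,\quad |M'\setminus M''|\le7.
\]
\end{lemma}

\begin{proof}
Choose disjoint sets $D_1,\dots,D_6\subseteq D$, each of size at least $\eta N/7$. By Corollary~\ref{count} there are at least $\gamma^2N/4-2\kappa N\ge\gamma^2N/5$ pairs $e_1,e_2\in M'$ with $x_0+y(e_1)=c(e_2)$. Each of $e_1,e_2$ determines the other, and $e_1\ne e_2$ because $x_0\notin X(M')$. Likewise there are at least $\gamma^2N/5$ pairs $e_3,e_4\in M'$ with $x(e_3)+y_0=c(e_4)$. The four edges are distinct in all but at most $4N$ of the resulting quadruples.

If we replace these four edges by $(x_0,y(e_1))$ and $(x(e_3),y_0)$, then six vertices are left uncovered. We group them into the pairs
\[
(x(e_1),y(e_3)),\qquad (x(e_2),y(e_4)),\qquad (x(e_4),y(e_2)).
\]
Each of these pairs determines the quadruple. Apply Lemma~\ref{expansion} to $(D_1,D_2)$, $(D_3,D_4)$ and $(D_5,D_6)$. Since $27\kappa N^2/\gamma+4N<\gamma^4N^2/25$, we can choose a quadruple of distinct edges for which none of the three pairs is exceptional for the corresponding sets. We can then link the three pairs by three further distinct edges of $M'$. For each pair $(x,y)$, with linking edge $(x',y')$, replace $(x',y')$ by $(x,y')$ and $(x',y)$.

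We have removed seven edges and added eight. The added edges have the colours $c(e_2)$ and $c(e_4)$, together with one colour from each $D_i$. So the new matching is rainbow.
\end{proof}

\section{Labellings of rich trees}

\begin{definition}
Let $n$ run through an infinite set of positive integers, and let $T_n$ be a rooted tree with $n$ vertices. The sequence $(T_n)$ is \emph{rich} if the following hold.
\begin{enumerate}[(R1)]
\item For every rooted tree $F$ we have $\liminf L_F(T_n)/n>0$.
\item For every $\delta>0$ there is $K$ such that, for large $n$, all but $\delta n$ vertices of $T_n$ lie in twigs with at most $K$ vertices.
\item Both sides of the bipartition of $T_n$ have $(1/2+o(1))n$ vertices.
\end{enumerate}
\end{definition}

\begin{theorem}\label{technical}
All but finitely many trees in a rich sequence have an $\alpha$-labelling.
\end{theorem}

The proof occupies the rest of this section. Let $T=T_n$ have bipartition $(A,B)$. Apply (R1) to a tree which has $F$ as a limb both at an even and at an odd depth. This shows that every $F$ occurs linearly often with its root on either prescribed side. Let $c_0>0$ be such that every $F$ with at most $200$ vertices occurs at least $2c_0n$ times with its root on each side. Choose constants with
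\[
1/n\ll1/J\ll1/p\ll1/k\ll1/K\ll\delta\ll\eps\ll\mu\ll\sigma\ll\lambda\ll c_0 .
\]
We require that (R2) holds for $\delta$ and $K$, that $p$ divides $J$, and that $s=\lambda k$, $g=\mu k$ and $\sigma k$ are integers. The notation $o(\cdot)$ and $O(\cdot)$ refers to $n\to\infty$ with these constants fixed.

Let $q$ be the largest prime with $2pq+3J\le\min(|A|,|B|)$. Put $N=pq$ and $\ell=p\lfloor q/4\rfloor$. Then $N=(1/4+o(1))n$ and $N-3p\le4\ell<N$. Let both $I_A$ and $I_B$ begin at $-4\ell-J$, so that every label has absolute value at most $N+o(n)$. We identify $\Z_N$ with the \emph{window} $W=[-(N-1)/2,(N-1)/2]$. The sum of two labels in $W$ lies in $(-N,N)$.

A \emph{piece} is a twig that is maximal among the twigs with at most $K$ vertices. Pieces are disjoint, and neither the stalk of a piece nor any ancestor of the stalk lies in a piece. Distinct pieces have distinct stalks, so there are at most $\delta n$ pieces. The \emph{type} of a piece is its isomorphism class together with the side of its root. Let $n_\tau$ be the number of pieces of type $\tau$.

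We first build a labelled forest $G$ without reference to its position in $T$. We then find $G$ inside $T$, and finally we extend its labelling.

\subsection{The periodic packing}

For $j=1,\dots,7$ let $A_j\subseteq I_A$ and $B_j\subseteq I_B$ be copies of $[(j-5)\ell,(j-4)\ell)$. Let $A_8$ be the interval of $\ell$ labels whose last label is the largest multiple of $p$ not exceeding $\max I_A-J$, and define $B_8$ in the same way. These \emph{blocks} are disjoint on each side. The eighth blocks differ from $[3\ell,4\ell)$ by a translation of size $o(n)$, and blocks $3$ to $6$ make up all but $O(1)$ elements of $W$. The \emph{colour blocks} $C_j=A_j+B_j$ are also disjoint.

A \emph{label slot} is the set of labels in one block that lie in one coset. It has $Q=|H|\ell/p$ elements. A \emph{colour slot} is the set of colours in one colour block that lie in one coset and have one parity. Thus a block has $k$ slots and a colour block has $2k$.

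Fix disjoint families of cosets $S_A,S_B,U,V,Z$, of sizes $s,s,2s,2s,10g+1$ respectively, and a subfamily $V'\subseteq V$ of size $s$. No label in $Z$ is used in this subsection. We \emph{reserve} the following cosets.
\begin{itemize}
\item In blocks $3$--$6$ we reserve $S_A$ on side $A$ and $S_B$ on side $B$. On both sides we reserve $U$ in blocks $2$--$7$, $V$ in blocks $3$ and $6$, and $V'$ in blocks $4$ and $5$.
\item We reserve $S_A\cup S_B\cup U$ in $C_3,\dots,C_6$, $V$ in $C_2$ and $C_7$, and $V'$ in $C_3$ and $C_6$.
\end{itemize}
Each of $A_j$, $B_j$ and $C_j$ then has the same number $r_j$ of reserved cosets, shown below. The table also defines two further sequences.
\[
\begin{array}{c|cccccccc}
j&1&2&3&4&5&6&7&8\\\hline
r_j&0&2s&5s&4s&4s&5s&2s&0\\
d_j&2s&s&s&7s&7s&s&s&2s\\
\nu_j&11g&11g&11g&\sigma k&\sigma k&11g&11g&11g
\end{array}
\]

Put $w_j=k-r_j+d_j-\nu_j$. Let $F_j$ be the forest with $\lfloor2w_jn_\tau/n\rfloor$ components of each type $\tau$. The pieces contain $(1/2\pm2\delta)n$ vertices on each side, and $1/k\ll1/K$. So $F_j$ has $w_j\pm5\delta k$ vertices on each side, and at most $3\delta k$ components. For each side, $F_j$ also has at least $c_0k\ge3s$ limbs which are paths $v_0v_1v_2v_3$ with the root $v_0$ on that side. These paths are disjoint. For each side we choose some of them and delete vertices as follows.
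\begin{itemize}
\item If $3\le j\le6$, delete $v_3$ from $s$ paths. These are the \emph{reservoir leaves}.
\item If $j\in\{4,5\}$, delete $v_1,v_2,v_3$ from $2s$ further paths. These paths are the \emph{switchers}.
\item Delete $v_3$ from $2s$ paths if $j\in\{1,8\}$, and from $s$ paths if $j\in\{2,7\}$. These are the \emph{balancing leaves}.
\end{itemize}
This removes $d_j$ vertices from each side. The remaining forest $F_j^\circ$ has $k-r_j-\nu_j\pm5\delta k$ vertices on each side. Its number of edges is between $2(k-r_j-\nu_j)-13\delta k$ and $2(k-r_j)$.

\paragraph{Labelling copies of $F_j^\circ$.}
Assign to the vertices of $F_j^\circ$ distinct label slots of $A_j$ or $B_j$, according to their side, avoiding $Z$ and the reserved cosets. Do this so that the parents of reservoir leaves receive the cosets of $S_B$ on side $A$ and the cosets of $S_A$ on side $B$. Assign to the edges distinct unreserved slots of $C_j$, so that at most one coset has exactly one of its two slots assigned. An unreserved coset with an unassigned slot is \emph{open} in $C_j$. If $j\ne4,5$, then at most $11g+7\delta k+1\le12g$ cosets are open in $C_j$.

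For each edge of $F_j^\circ$, Lemma~\ref{periodic} gives a map from the coset of the parent to the coset of the child, whose sums have the coset and parity assigned to the edge. We take the shift to be $\min B_j-\min A_j$ if the parent is on side $A$, and its negative otherwise. Each label in the slot of the root of a component now generates a labelled copy of that component. We put this copy into $G$ if all its labels lie in $A_j$ and $B_j$.

Since the maps are bijections, no label or colour is repeated. Moreover, every element of an assigned slot is used, unless it is within $10pK$ of an end of its block. There are at most $Q$ copies of each component.

\paragraph{Adding the balancing leaves and the switchers.}
Give each balancing leaf of $F_j$, for $j\in\{1,2\}$, its own reserved label slot from $V$ in block $j+2$ and its own reserved colour slot from $V$ in $C_{j+1}$. Label its copies by Lemma~\ref{periodic}, with shift $2\ell$. For $j\in\{7,8\}$ use block $j-2$, the colour block $C_{j-1}$ and shift $-2\ell$.

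For each switcher of $F_j$, where $j\in\{4,5\}$, assign reserved slots as follows, using every slot once. The vertex $v_1$ gets a slot from $U$ in block $j-2$, and $v_2$ gets a slot from $U$ in block $j$. The edge $v_0v_1$ gets a slot from $S_A\cup S_B$ in $C_{j-1}$, and $v_1v_2$ gets a slot from $U$ in $C_{j-1}$. Label the copies of $v_1$ and $v_2$ by Lemma~\ref{periodic}, with shifts $-2\ell$ and $2\ell$, and put $f(v_3)=f(v_1)+N$. The label $f(v_3)$ is intended to lie in block $j+2$, and the sums $f(v_0)+f(v_3)$ and $f(v_2)+f(v_3)$ are intended to lie in $C_{j+1}$. As $p$ divides $N$, their cosets are reserved there.

We add a copy of a balancing leaf or of a switcher to $G$ only if all these labels and sums lie in their intended blocks. This discards $o(n)$ copies. The numbers of slots match exactly, so all but $o(n)$ of the reserved labels and colours in $U\cup V$ are now used.

Consider a switcher in $G$, and let $c=f(v_0)+f(v_1)$. Then $-N<c<0$. Exchanging the labels of $v_1$ and $v_3$ preserves the two colours at $v_2$, and changes the colour of $v_0v_1$ from $c$ to $c+N$. We leave this choice open until the end of the proof. We say that the switcher \emph{owns} $c$ and $c+N$, and that their common residue modulo $N$ is \emph{switchable}. These are the only two representatives of that residue in $(-N,N)$. So one other edge may use the residue, provided that its colour lies in $(-N,N)$, and the switcher will then take the other representative. All but $o(n)$ of the residues in $S_A\cup S_B$ are switchable.

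\paragraph{Adding the reservoir leaves.}
Let $M_B$ consist of the edges $(x,y)\in M(S_B)$ such that $x$ is the label of the parent of a reservoir leaf on side $B$, the label $y$ lies in one of $B_3,\dots,B_6$, and $x+y$ is switchable. For each such edge, add the leaf to $G$ with label $y$. Define $M_A\subseteq M(S_A)$ in the same way with the sides exchanged, so that the first coordinate is again the label of the parent. These matchings contain all but $o(n)$ edges of $M(S_B)$ and $M(S_A)$.

Call a colour \emph{missing} if it neither appears on an edge of $G$ nor is owned by a switcher. We have $kQ\le n/16$, and we have accounted for all but at most $3\sigma k$ label slots on each side and all but at most $5\sigma k$ colour slots. Hence at most $\sigma n$ labels are unused and at most $\sigma n$ colours are missing.

\subsection{The extreme colours}

\begin{claim}\label{extreme}
Using unused labels and missing colours, we can add to $G$ two trees with $O(1)$ vertices and at most $2\mu n$ stars with at most $180$ leaves each, so that every colour $c$ which is still missing has $|c|<0.9N$.
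\end{claim}

\begin{proof}
We treat the lower end. The upper end is handled in the same way after negating all labels and colours, which preserves cosets. Translate the labels on each side by a multiple of $p$ so that the outermost block begins at $J$. The smallest label on each side then lies in $(-p,0]$. It suffices to cover every missing colour up to $1.2N$, using only labels up to $0.85N$. The latter condition keeps the constructions at the two ends disjoint.

Call the labels below $J$ the \emph{seed}. Join the smallest label on side $A$ to all seed labels on side $B$. Join the label $J-1$ on side $B$ to all other seed labels on side $A$. This tree uses every colour up to $2J-2$ exactly once. Each further colour $c$ will be covered by an edge from a \emph{centre} $x$ to a \emph{leaf} $y=c-x$ on the other side. The leaves will be distinct labels in $Z$ outside the seed. The centres will be labels in $Z$, possibly inside the seed, which are not leaves. Split $Z$ into a family $Z_1$ of $9g$ cosets, a family $Z_2$ of $g$ cosets and a single coset $\Gamma_0$.

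The \emph{cell} $t$ is the interval $[pt,p(t+1))$, and an \emph{atom} is the set of elements of a cell that lie in one coset. A missing colour up to $1.2N$ is \emph{regular} if its cell is contained in a colour block in which its coset is open. Only the three outermost colour blocks are involved. So for each $t$, the regular colours in the cells $3t$, $3t+1$ and $3t+2$ lie in at most $36g$ atoms. The cells $2t$ and $2t+1$ on the two sides contain exactly $36g$ atoms of labels in $Z_1$. Assign to each of the colour atoms a different one of these label atoms. Also assign to it a coset from $Z_2$, using each coset at most $36$ times for this value of $t$.

Suppose that a colour atom in the coset $\Gamma$ is assigned a label atom in $\Gamma'$ and the coset $\Gamma''\in Z_2$. By Lemma~\ref{weil}(i) there is $\beta$ with $\beta\Gamma=\Gamma'$ and $(1-\beta)\Gamma=\Gamma''$. For each regular colour $c$ in the atom, let its leaf $y$ be the element of the label atom congruent to $\beta c$ modulo $p$. Then the centre $x=c-y$ lies in $\Gamma''$, and $p(t-2)<x<p(t+3)$. Different colours in the atom receive different leaves and different centres. So each centre is used at most $5\cdot36=180$ times. Since $2J\le c\le1.2N$, we also have $J\le y\le0.85N$ and $x>0$.

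Call the other missing colours in $[2J-1,1.2N]$ \emph{exceptional}. Each of them is a multiple of $p$, or is within $10pK$ of $2J$, or belongs to a set of $o(n)$ colours which all exceed $N/3$. Here we use that the outermost colour block has no reserved cosets. Since $1/J\ll1/p$, for every $c\ge2J-1$ there are at most $2c/p$ exceptional colours up to $c$.

We cover the exceptional colours in increasing order. For the colour $c$, choose a leaf $y\in[0.6c,0.7c]$ on side $B$ such that $y$ and $c-y$ lie in $\Gamma_0$, and such that neither was chosen for an earlier exceptional colour. Corollary~\ref{count} gives at least $c/(50k^2)$ candidates, and at most $4c/p$ of them are excluded.

Only colours up to $4J$ have a centre in the seed, so the component containing the seed has $O(1)$ vertices. All other new components are stars with centres in $Z_2\cup\{\Gamma_0\}$. Counting both ends, there are at most $2\mu n$ of them.
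\end{proof}

\begin{claim}\label{place}
We can identify $G$ with an induced subforest of $T$, respecting sides, so that the following hold.
\begin{enumerate}[(i)]
\item A vertex outside $G$ with a child in $G$ has no other child, and its parent (if it has one) is outside $G$. There are at most $\sigma n$ such vertices.
\item The reservoir leaves of $G$ are leaves of $T$, and the switchers of $G$ are limbs of $T$.
\item For every rooted tree with at most $200$ vertices and each side, at least $c_0\sigma n/5$ limbs of $T$ are copies of it that are rooted on that side and are disjoint from $G$.
\end{enumerate}
\end{claim}

\begin{proof}
Root the stars from Claim~\ref{extreme} at their centres and root the two seed components anywhere. Extend each of these components by a path of two new vertices above its root. There are only finitely many possibilities for the extended seed components, so (R1) provides two disjoint limbs of $T$ which are copies of them. These limbs meet $O(1)$ pieces.

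Each component from the periodic packing is a subtree of a piece of a prescribed type, with the same root. We have $\sum_jr_j=\sum_jd_j$ and $8kQ\le n/2$. So the number of pieces of type $\tau$ that we need is at most
\[
Q\sum_j2w_jn_\tau/n\le(1-\sigma/4)n_\tau .
\]
If any are needed at all, then $n_\tau\ge n/(3k)$. We can therefore choose the required pieces so that they avoid the two seed limbs.

The pieces not chosen, other than those meeting the seed limbs, contain at least $c_0\sigma n/4$ copies of each limb considered in (iii). A limb with at most $200$ vertices meets at most $400$ other such limbs. Since $\mu\ll\sigma$, we can greedily find disjoint copies of the extended stars in these pieces, and (iii) still holds afterwards.

Property (ii) holds by construction. A vertex outside $G$ with a child in $G$ is either the stalk of a chosen piece or the lower of the two vertices added above a star or a seed component. This gives (i).
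\end{proof}

\subsection{Completing the labelling}

Let $S_0\subseteq S_B$ consist of $g$ cosets, and put $S_B'=S_B\setminus S_0$. Split $M_B$ into $M_0=M_B\cap M(S_0)$ and $M_B'=M_B\cap M(S_B')$. Call a vertex \emph{stray} if it is outside $G$, and call a label \emph{stray} if $G$ does not use it. These notions are fixed from now on, and there are at most $\sigma n$ of each.

To \emph{take} a parent, a label or a colour from one of the matchings $M_A$, $M_B'$, $M_0$ means to delete the edge containing it and to erase the label of the corresponding leaf. The three symbols always denote what remains of the matchings. Their colours are residues modulo $N$.

Let $R$ be the set of switchable residues in $S_0$. Put $t=\lceil\eps N\rceil$ and $m=|R|-t$. Take $3m-t$ colours from $M_B'$ and \emph{set them aside}. Split them into a set $R_1$ of size $2m$ and a set $R'$ of size $m-t$. Then $R_2=R\cup R'$ has size $2m$, and we fix a template on $P\cup R_1\cup R_2$ as in Lemma~\ref{template}.

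For each $z\in P$, of degree $d\le100$ in the template, choose a \emph{broom}. This is a limb of stray vertices which consists of a path $v_0v_1v_2v_3$, with root $v_0\in B$, and $d-1$ leaves attached to $v_3$. By Claim~\ref{place}(iii) we can choose the brooms to be disjoint.

\paragraph{Greedy steps.}
The three steps below take at most $7\sigma n$ further edges from $M_A$ and $M_B'$. So these matchings never lack more than $30\sigma N$ edges of $M(S_A)$ and $M(S_B')$. In each step we choose an integer from an interval of length at least $N/300$, subject to at most $102$ conditions of the kind covered by Corollary~\ref{count}. If the matchings were complete, there would be at least $(\lambda/2)^{102}N/1200$ candidates. Each absent edge excludes at most $102$ of them. As $\sigma\ll\lambda$, a choice is always available.

\emph{Step 1: stray vertices.} We label the stray vertices in order of increasing depth. Consider a stray vertex on side $B$, say; on side $A$ we use $M_A$ instead of $M_B'$. By Claim~\ref{place}(i) it has at most two labelled neighbours, and if it has two then one of them is stray and has its label in $W$. Hence there is an interval of at least $N/3$ labels $y\in W$ such that $|x+y|<N$ for the label $x$ of each labelled neighbour. Choose such a $y\in Y(M_B')$ for which each sum $x+y$ belongs to $C(M_B')$ modulo $N$. Take this label and these colours.

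We also require that $y$ is not congruent modulo $N$ to the label of the root of any component of $G$. This excludes at most $\sigma n$ more candidates. It guarantees that, whenever a stray vertex has two labelled neighbours, the two new colours are different modulo $N$.

Brooms are treated differently, once their root $v_0$ has been labelled in this way. Consider the $d$ neighbours in the template of the corresponding vertex $z\in P$. They are residues modulo $N$, and they lie in an arc of length at most $0.99N$. So they have representatives $c_1,\dots,c_d$ within $0.495N$ of some point $c^*\in[-N/2,N/2]$. In particular, each $c_i$ lies in $(-N,N)$.

Choose a label $x\in Y(M_A)$ for $v_1$ with $|x-c^*|\le N/250$, such that $f(v_0)+x\in C(M_B')$ and every $y_i=c_i-x$ is in $Y(M_B')$. Note that $|y_i|\le0.499N$, so that $y_i\in W$. Take these labels and this colour. Then choose a label $x'\in Y(M_A)$ for $v_3$ such that every $x'+y_i$ is in $C(M_B')$, and take this label and these colours too. Corollary~\ref{count} applies to both choices, because none of $f(v_0)$, $c_i$ and $y_i$ is divisible by $p$.

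The labels $y_1,\dots,y_d$ will go to $v_2$ and the $d-1$ leaves, in an order to be decided at the end. The set of colours at $v_3$ does not depend on this order, while the edge $v_1v_2$ can be given any one of the colours $c_1,\dots,c_d$.

\emph{Step 2: stray labels.} Let $y$ be a stray label, on side $B$ say. Choose a parent $x\in X(M_B')$ with $|x+y|<N$ and $x+y\in C(M_B')$. Take this parent and this colour, and give the label $y$ to the leaf at $x$.

\emph{Step 3: missing colours.} Let $c$ be a missing colour, so that $|c|<0.9N$. Choose $x\in X(M_B')$ and $y\in Y(M_B')$ with $x+y=c$ as integers. Take this parent and this label, and give the label $y$ to the leaf at $x$.

\paragraph{Switchings.}
Every unlabelled vertex is now the leaf of a deleted edge, and every unused label is the label of a deleted edge. On each side there are equally many of the two. Let $h\le30\sigma N$ be the total number of unlabelled vertices. Every colour not owned by a switcher has been used exactly once.

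The edges of $T$ that have no colour yet are $h$ leaf edges, one edge in each of the $3m$ brooms, and one edge in each switcher. There are as many colours as edges, so exactly $h+3m$ switchable residues are unused. Of these, $3m-t$ were set aside. We call the other $h+t$ \emph{free}.

While there is an unlabelled leaf, let $x_0$ be the label of its parent and let $y_0$ be an unused label on its side. Apply Lemma~\ref{switch} to $M_A$ or $M_B'$, as appropriate, with $D$ the set of free residues and with
\[
\gamma=\lambda/2,\qquad \kappa=250\sigma,\qquad \eta=\eps .
\]
Relabel the leaves accordingly. The eight new edges are kept for good, and later applications use only the surviving original edges. All the labels involved are in $W$, so the new colours lie in $(-N,N)$. Each application reduces both the number of unlabelled leaves and the number of free residues by one, so $|D|\ge t$ throughout. The matchings never lack more than $30\sigma N+7h\le\kappa N$ edges. Hence we can continue until all vertices are labelled and exactly $t$ residues are free.

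Next we move the free residues into $R$, using the matching $M_0$, which is still untouched. For each free residue $c\notin R$, choose $x\in X(M_0)$ and $y\in Y(M_0)$ with $x+y\equiv c\pmod N$. This is possible by Corollary~\ref{count}, since $\eps\ll\mu$. The vertices $x$ and $y$ lie on different edges of $M_0$, because $c\notin R$. Take both, and give the label $y$ to the leaf at $x$. This uses $c$, frees two residues of $R$ and leaves one leaf unlabelled.

After this there are $h'\le t$ unlabelled leaves and $h'+t$ free residues, all of them in $R$. Apply Lemma~\ref{switch} $h'$ times to $M_0$, now with $\gamma=\mu$, $\kappa=10\eps$ and $\eta=\eps$. These applications release only colours of $M_0$, which lie in $R$. At the end all vertices are labelled, and the free residues form a set $R''\subseteq R$ of size $t$.

\paragraph{Absorption.}
The set $R^*=R'\cup R''$ is a subset of $R_2$ of size $m$, and the unused switchable residues are exactly those in $R_1\cup R^*$. Take a perfect matching between $P$ and $R_1\cup R^*$ in the template. Order the labels in each broom so that its undecided edge uses the residue matched to it. Every switchable residue is now used by exactly one edge other than the undecided edge of its switcher, and that edge has a colour owned by the switcher. Set each switcher to use the other colour that it owns. Every label and every colour is then used exactly once. This proves Theorem~\ref{technical}. \qed

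\section{Random trees are rich}

It remains to check (R1)--(R3) for random trees, with exponentially small error probability. The arguments are in the spirit of Schwenk \cite{Schwenk} and Aldous \cite{Aldous}, and we include them for completeness. We begin with isomorphism classes. In this section, sums over $T$ or $F$ run over isomorphism classes of rooted trees.

Let $R(x)=\sum_Tx^{|T|}$. It is classical \cite{Otter} that
\[
R(x)=x\exp\Big(\sum_{j\ge1}R(x^j)/j\Big),
\]
that the radius of convergence $\varrho$ of $R$ lies in $(0,1)$, that $R(\varrho)=1$, and that there are $\Theta(\varrho^{-n}n^{-3/2})$ rooted trees with $n$ vertices. Define
\[
\Lambda=1+\sum_{j\ge2}\sum_T|T|\varrho^{j|T|},\qquad
\pi(F)=\frac1\Lambda\Big(\varrho^{|F|}+\sum_{j\ge2}\sum_TL_F(T)\varrho^{j|T|}\Big).
\]

\begin{lemma}\label{tails}
Fix a rooted tree $F$ and $\xi>0$. All but an exponentially small proportion of the rooted trees $T$ with $n$ vertices satisfy $L_F(T)=(\pi(F)\pm\xi)n$ and have $(1/2\pm\xi)n$ vertices on each side.
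\end{lemma}

\begin{proof}
Give $T$ the weight $x^{|T|}u^{L_F(T)}$, and let $y_m$ be the total weight of the trees with at most $m$ vertices. Put
\[
E(x,u)=\sum_{j\ge2}\frac1j\sum_Tx^{j|T|}u^{jL_F(T)}.
\]
This function is smooth near $(\varrho,1)$, since $L_F(T)\le|T|$ and $\varrho^2<\varrho$. Decomposing a tree at its root shows that, for $m\ge|F|$,
\[
y_{m+1}\le\Phi(x,y_m,u),\qquad\text{where }\ \Phi(x,y,u)=xe^{y+E(x,u)}+(u-1)x^{|F|}.
\]
At $(\varrho,1,1)$ we have $\Phi=1$, $x\Phi_x=\Lambda$ and $u\Phi_u=\Lambda\pi(F)$. Take $u=e^h$ and $x=\varrho e^{-\pi(F)h-\xi|h|/2}$, where $h\ne0$ is small and has either sign. Then
\[
\Phi(x,1,u)=1-\Lambda\xi|h|/2+O(h^2)\le1 .
\]
Also $y_{|F|}\le1$ for small $h$, because $y_{|F|}<R(\varrho)=1$ when $h=0$. By induction, $y_m\le1$ for all $m$. An $n$-vertex tree with $h(L_F(T)-\pi(F)n)\ge\xi|h|n$ has weight at least $\varrho^ne^{\xi|h|n/2}$. So there are at most $\varrho^{-n}e^{-\xi|h|n/2}$ such trees.

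For the bipartition, let $\Delta(T)$ be the number of vertices at even depth minus the number at odd depth. Define $y_m^\pm$ and $E^\pm$ as above, with $\pm\Delta$ in place of $L_F$. Then
\[
y_{m+1}^\pm\le xu^{\pm1}\exp(y_m^\mp+E^\mp(x,u)).
\]
Put $\omega=\sum_{j\ge2}\sum_T\Delta(T)\varrho^{j|T|}$ and $z=(1-\omega)/2$. Take $u=e^h$ and $x=\varrho e^{-\xi h/2}$ with $h>0$ small. If $y_m^\mp\le1\mp zh$, then
\[
y_{m+1}^\pm\le1\pm(1-z-\omega)h-\Lambda\xi h/2+O(h^2)\le1\pm zh .
\]
By induction from $y_0^\pm=0$, both sequences are bounded by $2$. So at most $4\varrho^{-n}e^{-\xi hn/2}$ trees with $n$ vertices have $|\Delta(T)|\ge\xi n$.
\end{proof}

\begin{lemma}\label{twigs}
If $L_F(T_n)/n\to\pi(F)$ for every rooted tree $F$, then $(T_n)$ satisfies (R1) and (R2).
\end{lemma}

\begin{proof}
Property (R1) holds because $\pi(F)>0$. Let $\deg F$ be the degree of the root of $F$, and let $F^+$ be $F$ with a new root added above the old one. We need three facts:
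\begin{equation}\label{facts}
\sum_F\pi(F)=1,\qquad\sum_F\pi(F)\deg F=1,\qquad\pi(F^+)\ge c_1\pi(F),
\end{equation}
where $c_1>0$ is an absolute constant. The first follows from $R(\varrho)=1$ and $\sum_FL_F(T)=|T|$. The second follows from
\[
\sum_Fx^{|F|}\deg F=R(x)\sum_{j\ge1}R(x^j)\qquad\text{and}\qquad\sum_FL_F(T)\deg F=|T|-1 .
\]
For the third, note that $L_F(T)\le|T|$, and that $L_F(T)=0$ unless $|T|\ge|F|$. The asymptotic count of rooted trees then gives $\pi(F)=\Theta(\varrho^{|F|})$, uniformly in $F$.

Let $\chi(F',F)$ be the number of children of the root of $F'$ whose limb is a copy of $F$. Counting in $T_n$ gives
\[
\sum_{F'}\pi(F')\chi(F',F)\le\pi(F).
\]
By \eqref{facts} both sides sum to $1$ over $F$, so equality holds for every $F$.

Let $N_j(F)$ count the vertices at depth $j$ in $F$ that have no proper ancestor with exactly one child. Put $b_j=\sum_F\pi(F)N_j(F)$ and $a_j=\sum_F\pi(F^+)N_j(F)$. Then $b_0=1$ and $a_j\ge c_1b_j$, and the equality just proved gives
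\[
b_{j+1}=\sum_{F':\,\deg F'\ge2}\pi(F')\sum_F\chi(F',F)N_j(F)=b_j-a_j .
\]
Hence $b_j\to0$ and $\sum_ja_j=1$.

Count each vertex of $T_n$ that lies in a twig according to the smallest twig containing it. This shows that the number of vertices in twigs with at most $K$ vertices is $\sum_{|F|\le K}L_{F^+}(T_n)\sum_jN_j(F)$. Divided by $n$, this tends to $\sum_{|F|\le K}\pi(F^+)\sum_jN_j(F)$, which tends to $\sum_ja_j=1$ as $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that the theorem fails for isomorphism classes. Then, along some infinite sequence of $n$, a proportion $e^{-o(n)}$ of the $n$-vertex trees have no $\alpha$-labelling. Every tree has between $1$ and $n$ rootings, so the same is true of rooted trees. By Lemma~\ref{tails} and a diagonal argument, there is a sequence of rooted trees with no $\alpha$-labelling which satisfies (R3) and has $L_F(T_n)/n\to\pi(F)$ for every $F$. By Lemma~\ref{twigs} this sequence is rich, contradicting Theorem~\ref{technical}.

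For trees on $\{1,\dots,n\}$, weight each rooted tree $T$ by $1/|\mathrm{Aut}\,T|$. Then $R(x)=xe^{R(x)}$, $\varrho=1/e$ and $R(\varrho)=1$, and the $n$-vertex trees have total weight $n^{n-1}/n!$. The proofs above apply with all terms indexed by $j\ge2$ omitted, and with $(u-1)x^{|F|}$ divided by $|\mathrm{Aut}\,F|$. Now $\Lambda=1$ and $\pi(F)=e^{-|F|}/|\mathrm{Aut}\,F|$, and \eqref{facts} holds with $c_1=1/e$.
\end{proof}

\section{Concluding remarks}

We have made no attempt to estimate the constant $c$ in Theorem~\ref{main}, and the hierarchy in Section~4 makes it extremely small. Our argument does not prove the graceful tree conjecture, since it relies on finding many prescribed limbs. In particular, it says nothing about trees with few leaves or trees dominated by a few large stars.

Some condition on the limbs is needed for $\alpha$-labellings. Suppose that all degrees of $T$ are odd. Then the sum of the colours, which equals $\sum_v\deg(v)f(v)$, has the same parity as the sum of the labels. Both sums depend only on $|A|$ and $|B|$, and their parities can differ; see \cite{HKR,BCMRS} for obstructions of this kind. It would be interesting to know whether, for large trees of bounded degree with linearly many leaves, such divisibility conditions are the only obstructions. Lemma~\ref{switch} needs only a supply of leaves with distinct parents. What is lacking is a substitute for the switchers, the brooms and the construction at the two ends in trees whose local structure is restricted.

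\end{document}
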